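\documentclass[a4paper,12pt]{article}
\usepackage{amsthm,amsfonts,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Ent}{\mathbf{H}}
\newcommand{\Inf}{\mathbf{I}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\tree}{\mathcal{T}}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\tp}{top}
\DeclareMathOperator{\BP}{BP}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\aut}{aut}

\begin{document}
\title{The Threshold Constant and Hitting Time\\ of Non-Vertex-Balanced Factors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Gerke and McDowell proved that the threshold for an $H$-factor in $G(n,p)$ has order $n^{-1/m(H)}$ if some vertex of $H$ lies in no densest subgraph. For every such $H$ we show that there is a constant $c_H$ for which $c_Hn^{-1/m(H)}$ is a sharp threshold, and that the critical window has relative width $\Theta(n^{-1/2})$. We also identify the exact step of the random graph process at which the factor appears.
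\end{abstract}

\section{Introduction}

We start with an informal account; the definitions follow it. Gerke and McDowell \cite{GM} found the threshold for an $H$-factor, up to a constant factor, for every non-vertex-balanced graph $H$. Our main result, Theorem~\ref{main}, replaces their upper and lower constants by a single one. The proof has two parts. First, the edges of $H$ outside its densest subgraphs cost nothing: the factor appears at the very moment at which there are enough disjoint copies of those subgraphs. Second, the largest number of such copies, divided by $n$, has a limit. The second part is an optimisation problem on a sparse random structure, and it takes most of the work.

An \emph{$H$-factor} of a graph is a set of vertex-disjoint copies of $H$ covering every vertex. Throughout, $H$ is a fixed graph with $h$ vertices and at least one edge, and $h$ divides $n$ whenever factors are discussed. The density of a graph $F$ on at least two vertices is $e(F)/(v(F)-1)$, and $m=m(H)$ is the largest density of a subgraph of $H$. The \emph{core} $K$ of $H$ is the union of its subgraphs of density $m$. We call $H$ \emph{non-vertex-balanced} if $v(K)<h$, and \emph{strictly balanced} if no proper subgraph has density $m$.

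Ruci\'nski \cite{Ru} and Alon and Yuster \cite{AY} showed that the threshold has order $n^{-1/m}$ when $H$ has a vertex of degree less than $m$. Johansson, Kahn and Vu \cite{JKV} found its order for strictly balanced $H$ and made a conjecture for all $H$, the non-vertex-balanced case of which is the theorem of \cite{GM}. For strictly balanced graphs much more is now known. Using Kahn's work on Shamir's problem \cite{Kahn}, Riordan \cite{Ri} and Heckel \cite{He} obtained the leading constant for cliques, and Burghart, Heckel, Kaufmann, M\"uller and Pasch \cite{BHKMP} did so for every strictly balanced graph. The hitting time for cliques is determined in \cite{HKMP}.

In those results the last obstruction is a vertex in no copy of $H$. For non-vertex-balanced $H$ the obstruction is global. When $H$ is a matching with isolated vertices added, the constant can be read off from Karp and Sipser \cite{KS}. We show that it exists in every case.

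\begin{theorem}\label{main}
For every non-vertex-balanced graph $H$ there is a constant $c_H\in(0,\infty)$ such that, for fixed $c>0$,
\[
\Pr\bigl(G(n,cn^{-1/m(H)})\text{ has an $H$-factor}\bigr)\to
\begin{cases}1&\text{if }c>c_H,\\ 0&\text{if }c<c_H.\end{cases}
\]
\end{theorem}

Give the edges of $K_n$ independent uniform weights in $[0,1]$, and let $G_p$ consist of those of weight at most $p$. Let $\tau_H$ be the least $p$ for which $G_p$ has an $H$-factor, and $\tau_K$ the least $p$ for which it has $n/h$ vertex-disjoint copies of $K$. Clearly $\tau_K\le\tau_H$.

\begin{theorem}\label{hit}
For every $H$, with high probability (w.h.p.) $\tau_H=\tau_K$.
\end{theorem}

\begin{theorem}\label{window}
Let $H$ be non-vertex-balanced. There are $p_0=(c_H+o(1))n^{-1/m}$ and a constant $C$ such that, for every fixed $x>0$,
\begin{align*}
\Pr\bigl(|\tau_H/p_0-1|>xn^{-1/2}\bigr)&\le C/x^2+o(1),\\
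\sup_p\Pr\bigl(|\tau_H/p-1|\le xn^{-1/2}\bigr)&\le Cx+o(1).
\end{align*}
\end{theorem}

Our tool for the existence of $c_H$ needs some further notation. A \emph{network} $\cN$ on $[n]$ consists of permutations $g_1,\dots,g_r$ of $[n]$ and a mark $o_v$, from a fixed finite set, at each vertex. In the \emph{random network} the permutations are uniform, the marks have a fixed law, and all are independent. Given a colouring $\sigma$ of $[n]$ by a fixed finite set, the \emph{$R$-pattern} at $v$ is the list of the pairs $(o_{wv},\sigma_{wv})$, indexed by the reduced words $w$ of length at most $R$ in the $g_i^{\pm1}$. Fix $R_0$ and finitely many real functions $\varphi_j$ of $R_0$-patterns, and put
\[
U(\sigma,\cN)=\min_j\sum_v\varphi_j(R_0\text{-pattern at }v),\qquad \val(\cN)=\max_\sigma U(\sigma,\cN).
\]

\begin{theorem}\label{local}
For the random network, $\val(\cN)/n$ converges in probability to a constant.
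\end{theorem}

Convergence of this kind was conjectured for random regular graphs in \cite{HLS}. It follows from interpolation under a convexity hypothesis \cite{BGT}, which we do not have for general cores; see also \cite{BBS} for a second moment criterion and \cite{Ho} for non-convex Gaussian spin glasses. As we know of no published result that covers Theorem~\ref{local}, we prove it in Section~\ref{sec:local}.

\section{Preliminaries}

We will use four known results.

\begin{theorem}[Ruci\'nski \cite{Ru}]\label{ruc}
For every graph $F$ with an edge and every $\varepsilon>0$ there is $c$ such that w.h.p.\ $G(n,cn^{-1/m(F)})$ has disjoint copies of $F$ covering all but $\varepsilon n$ vertices.
\end{theorem}

\begin{theorem}[Johansson, Kahn, Vu \cite{JKV}]\label{jkv}
For some $p=n^{-1/m+o(1)}$, w.h.p.\ $G(n,p)$ has an $H$-factor.
\end{theorem}

The next is a case of \cite[Theorem 1.6]{FKNP}, since a uniform perfect matching contains $j$ given edges with probability at most $(e/N)^{(k-1)j}$.

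\begin{theorem}[Frankston, Kahn, Narayanan, Park]\label{shamir}
For each $k\ge2$ there is $C$ such that $CN\log N$ random edges of the complete $k$-partite $k$-uniform hypergraph with parts of size $N$ contain a perfect matching w.h.p.
\end{theorem}

\begin{theorem}[Bowen \cite{Bo1,Bo2}]\label{bowen}
Let $X$ be an invariant random colouring of the free group of rank $r$ by a finite set. Let $\alpha$ and $\alpha_i$ be its $R$-patterns at the identity and at the $i$th generator. Then
\[
f_R=(1-2r)\Ent(\alpha)+\sum_{i=1}^r\Ent(\alpha,\alpha_i)
\]
decreases to a limit $f\ge-\infty$ as $R\to\infty$. Moreover
\[
f=\inf_O\limsup_n\frac1n\log\E\,\#\{\text{colourings of $[n]$ with empirical pattern law in }O\},
\]
where $O$ ranges over weak neighbourhoods of the law of $X$ and the expectation is over $r$ independent uniform permutations.
\end{theorem}

Here $\Ent$ is Shannon entropy, and $\Inf$ will be mutual information. We also use the inequalities of Harris, Janson, Azuma and Talagrand (see \cite{JLR}), those of Efron--Stein and Pinsker, and the bound
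\begin{equation}\label{dv}
\E_{Q}\,\phi\le D(Q\,\|\,Q')+\log\E_{Q'}\,e^{\phi}
\end{equation}
for relative entropy $D$.

Call a graph $T$ with $1\le v(T)\le h$ \emph{tight} if $e(J)\le m(v(J)-1)$ for all non-empty $J\subseteq T$, with equality for $J=T$. Tight graphs are connected, and for $p=\Theta(n^{-1/m})$ each has $\Theta(n)$ copies in $G_p$ in expectation. Let $S(G)$ be the union of the tight subgraphs of $G$.

\begin{lemma}\label{tight}
(a) In $H$, or in a tight graph, the union of two tight subgraphs with a common vertex is tight.

(b) The maximal tight subgraphs of $H$, which we call \emph{cells}, are induced and partition $V(H)$. Those with an edge are the components of $K$. Any $j\ge2$ cells are joined by fewer than $m(j-1)$ edges.

(c) If $p\le n^{-1/m+o(1)}$ then w.h.p.\ $S(G_p)$ has maximum degree $n^{o(1)}$.
\end{lemma}

\begin{proof}
If a tight graph $T$ meets a graph $F$, then $e(T\cap F)\le m(v(T\cap F)-1)$. So adding $T$ to $F$ adds at least $m$ times as many edges as vertices. This gives (a). Part (b) follows, because $j$ cells joined by at least $m(j-1)$ edges would span a tight graph. The same observation shows that every fixed moment of the number of tight subgraphs through a given vertex of $G_p$ is $n^{o(1)}$. Markov's inequality gives (c).
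\end{proof}

\section{Theorems \ref{main} and \ref{window}}

In this section we assume Theorems~\ref{hit} and~\ref{local}. Let $\nu(G)$ be the largest number of vertex-disjoint copies of $K$ in $G$. We show that $\nu(G_p)$ grows steadily with $p$, and that $\nu(G_p)/n$ converges.

\begin{lemma}\label{grow}
Let $p=\Theta(n^{-1/m})$. Then $\operatorname{Var}\nu(G_p)=O(n)$ and, uniformly for $n^{-1/2}\le\delta\le1/2$,
\[
\E\,\nu(G_p)-\E\,\nu(G_{(1-\delta)p})=\Omega(\delta n).
\]
\end{lemma}

\begin{proof}
Deleting an edge lowers $\nu$ by at most one, and at most $e(K)\nu$ edges lower it at all. The variance bound follows from the Efron--Stein inequality.

Suppose there are $a$ isomorphism types $F$ of tight graph with an edge, and let $X_F$ count the components of $S(G_p)$ of type $F$. Condition on the presence of given disjoint copies of all $a$ types. They are components of $S(G_p)$ unless $G_p$ has a tight subgraph $T$ that meets them and is not contained in one of them. If $T$ has $j\ge1$ vertices in the given copies, it needs at least $\max\{1,m(v(T)-j)\}$ further edges. So the expected number of such $T$ is $O(1)$, and by Harris's inequality there are none with probability $\Omega(1)$. Hence $\E\prod_FX_F=\Omega(n^a)$. As $X_F\le n$, with probability $\Omega(1)$ all the $X_F$ are $\Omega(n)$.

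On this event, w.h.p.\ $\Omega(\delta n)$ components of each type lose an edge on passing to $G_{(1-\delta)p}$. For a suitable integer $u=\Omega(\delta n)$, select $hu(ha+1)^{h-v(F)}$ of these damaged components of each type $F$. Take a largest packing of copies of $K$ in $G_{(1-\delta)p}$. A selected component of type $F$ contains at most $h$ cells of the packing, each with fewer than $v(F)$ vertices. In $G_p$ we can therefore move all these cells to distinct selected components of their own types, and still have at least $hu$ unused selected components of every type. These provide $u$ more copies of $K$.
\end{proof}

\begin{lemma}\label{limit}
For each $c>0$, if $p=cn^{-1/m}$ then $\nu(G_p)/n$ converges in probability to a constant $\gamma(c)$.
\end{lemma}

\begin{proof}
For tight $T$, let $T^-$ be the spanning subgraph formed by the proper tight subgraphs of $T$, and let $\tp(T)=E(T)\setminus E(T^-)$. Call $T$ \emph{prime} if $\tp(T)\ne\emptyset$. The components of $T^-$ are tight by Lemma~\ref{tight}, so if there are $k$ of them then $|\tp(T)|=m(k-1)$. Every edge of a tight graph is in the top of a prime subgraph, namely a minimal tight subgraph containing it. Thus $\nu(G_p)=\nu(\cP)$, where $\cP$ is the family of prime subgraphs of $G_p$, and $\nu(\cP)$ is the largest number of disjoint copies of $K$ whose prime subgraphs all lie in $\cP$.

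\emph{Independent coins.} Give each prime $T\subseteq K_n$ an independent coin, which succeeds with probability $q_T=1-\exp(-p^{|\tp(T)|})$. Let $\cP^*$ consist of the primes $T$ for which the coins of all prime subgraphs, including $T$, succeed. We claim that the relative entropy of $\cP$ with respect to $\cP^*$ is $o(n)$.

Let $\cP_0$ be a possible value of $\cP$, with union $S$. Let $\partial$ be the set of primes outside $\cP_0$ whose proper prime subgraphs are all in $\cP_0$, and let $\partial'$ consist of those members of $\partial$ whose top is disjoint from $S$. Then
\begin{align*}
\Pr(\cP^*=\cP_0)&=\prod_{T\in\cP_0}q_T\cdot\exp\Bigl(-\sum_{T\in\partial}p^{|\tp(T)|}\Bigr),\\
\Pr(\cP=\cP_0)&\le p^{e(S)}\exp\Bigl(-\sum_{T\in\partial'}p^{|\tp(T)|}+\Delta\Bigr).
\end{align*}
The second line is Janson's inequality, with $\Delta$ the sum of $p^{|\tp(T)\cup\tp(T')|}$ over distinct $T,T'\in\partial'$ whose tops meet.

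If distinct primes $T,T'$ have a common top edge, then $T\cap T'$ is not tight, and so $e(T\cup T')>m(v(T\cup T')-1)$. The sum of $p^{e(T\cup T')}$ over all such pairs is therefore $n^{1-\Omega(1)}$. Taking $\cP_0=\cP$, this bounds $\E\Delta$ and, up to a constant, the expectation of $\sum_{T\in\cP}|\tp(T)|-e(S)$. Each $T\in\partial\setminus\partial'$ has $T^-$ and one further edge in $G_p$, so these contribute $O(np)$ in expectation. Replacing each $q_T$ by $p^{|\tp(T)|}$ costs another $O(np)$. This proves the claim.

One coin changes $\nu(\cP^*)$ by at most one, and $\nu(\cP^*)\ge j$ is certified by $O(j)$ coins. By Talagrand's inequality, a deviation of $\varepsilon n$ from the mean has probability $e^{-\Omega(n)}$. So \eqref{dv} gives $\nu(\cP)=\E\,\nu(\cP^*)+o(n)$ w.h.p. It remains to prove that $\E\,\nu(\cP^*)/n$ converges.

\emph{Requests.} For each type $T$ of prime, order the components $C_1,\dots,C_k$ of $T^-$ and choose a root in each. Fix a large integer $d$, and give the vertices independent uniform names in $[d^3]$. Take a Poisson process of \emph{requests} $(T;i_1,\dots,i_k;x_1,\dots,x_k)$, with $i_j\in[d]$ and $x_j\in[n]$, each with mean
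\[
p^{|\tp(T)|}/\aut(T)=c^{|\tp(T)|}n^{1-k}/\aut(T).
\]
We process these in increasing order of $v(T)$. For each $j$, list the embeddings of $C_j$ with root at $x_j$ whose prime subgraphs have all been accepted, in lexicographic order of names. Discard the list if it has more than $d$ entries or a tie. If the $i_j$th entries exist for all $j$ and are vertex-disjoint, accept the copy of $T$ which they define. Let $\cP^d$ be the accepted family.

Regard the coin of a prime as the sum of $\aut(T)$ independent Poisson variables, one for each embedding. The procedure just described is then the coin model with the discarded lists ignored. Under this coupling $\cP^d\subseteq\cP^*$, and each member of $\cP^*\setminus\cP^d$ contains a vertex with a discarded list. The lists formed from $\cP^*$ have expected length $O(1)$, because the tops cover the edges of a tight graph. Hence the expected number of such vertices is $O(n/d)$, and $\E|\nu(\cP^*)-\nu(\cP^d)|=O(n/d)$.

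\emph{Networks.} The requests form a hypergraph with finitely many kinds of edge. The members of $\cP^d$ through a vertex are determined by a ball of bounded radius in it, and the size of this ball has bounded second moment.

Fix a large integer $w$. A kind of request with $k$ vertices and total mean $\lambda n$ is the union of $w$ independent batches. Replace each batch by the tuples $(x,g_1x,\dots,g_{k-1}x)$, using $k-1$ new uniform permutations, where each $x$ is included with probability $\lambda/w$. Comparing sampling with and without replacement, we can do this while changing $O_d(n/w^2)$ requests per batch in expectation. By the Cauchy--Schwarz inequality, $\E\,\nu(\cP^d)$ changes by $O_d(nw^{-1/2})$.

We now have a random network, whose marks record the names and the choices of $x$. Let a colour at $v$ be either blank, or a component $K_j$ of $K$ together with an embedding of it through $v$, written using words of bounded length. Let $\varphi_j$ indicate that $v$ is the root of such an embedding of $K_j$, that its prime subgraphs are accepted, and that all its vertices describe the same embedding. Only $o(n)$ vertices are near short cycles in expectation, so $\E|\nu(\cP^d)-\val|=o(n)$. Apply Theorem~\ref{local}, and let $w$ and then $d$ tend to infinity.
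\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By Lemma~\ref{grow}, $\gamma$ is strictly increasing. It is continuous, since deleting edges at random gives $\gamma((1-\delta)c)\ge(1-\delta)^{e(K)}\gamma(c)$. Counting tight subgraphs shows that $\gamma(c)\to0$ as $c\to0$, and Theorem~\ref{ruc} gives $\gamma(c)\to1/v(K)>1/h$ as $c\to\infty$. Let $c_H$ be the unique solution of $\gamma(c_H)=1/h$. Then $n^{1/m}\tau_K\to c_H$ in probability, and Theorem~\ref{hit} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{window}]
We may work with $\tau_K$. Define $p_0$ by $\E\,\nu(G_{p_0})=n/h$, so that $n^{1/m}p_0\to c_H$. The first bound follows from Lemma~\ref{grow} and Chebyshev's inequality.

For the second we need only consider $p$ close to $p_0$. Given $S=S(G_{2p_0})$, the event $\tau_K\le2yp_0$ depends on $e(S)$ independent indicators of mean $y$. By the Cauchy--Schwarz inequality, its probability has derivative at most $\sqrt{e(S)/(y(1-y))}$ in $y$. Since $\E\,e(S)=O(n)$, the result follows.
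\end{proof}

\section{Theorem \ref{hit}}

As in \cite{GM}, we embed the cells first and then join them up. We cannot sprinkle new edges, so we must use edges which are conditioned to create no further tight subgraph. We find them by adapting Riordan's coupling \cite{Ri}. As in \cite{He}, the difficulty comes from short cycles; the next lemma lets us avoid them. Cycles in hypergraphs are Berge cycles, of length at least two.

\begin{lemma}\label{girth}
Fix $k\ge2$. There is $q\le3N^{1-k}\log^3N$ such that the random $k$-partite $k$-uniform hypergraph with parts of size $N$ and edge probability $q$ has, with probability $1-N^{-1+o(1)}$, a perfect matching no edge of which lies on a cycle of length at most $h$.
\end{lemma}

\begin{proof}
Put $t_0=N\log^3N$, and take a sequence of $t\le5t_0$ independent uniform edges. A \emph{potential circuit} consists of $s$ distinct indices in cyclic order, $2\le s\le h$, with a part assigned to each of the $s$ links, and with different parts at consecutive links. It is a \emph{circuit} if the two edges of each link agree in its part, which has probability $N^{-s}$. Give the potential circuits independent uniform weights in $[0,1]$. Let $\cG(t,\theta)$ be what remains after deleting the edges of all circuits of weight at most $\theta$, and let $a(t,\theta)$ be the probability that it has a perfect matching. Repeated use of Theorem~\ref{shamir} gives $a(t,0)=1-N^{-\omega(1)}$ for $t\ge t_0$.

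Suppose we append at most $h$ new edges, either independent or conditioned to form a given circuit. The probability that this creates any other circuit is $N^{-1+o(1)}$. Indeed, another circuit through a new edge and $u\ge0$ old edges requires at least $u+1$ further coincidences.

Now $a(t,0)-a(t,1)$ is the probability that, as $\theta$ increases, the deletion of some circuit destroys the last perfect matching. Condition on a given circuit of length $s$ and weight $\theta$. Up to $N^{-1+o(1)}$, the chance that it does so is the chance that $\cG(t-s,\theta)$ has no perfect matching but gains one when the circuit is added. A matching uses no two consecutive edges of the circuit, and any set of pairwise non-consecutive edges is independent and uniform. So this chance is at most
\[
2^h\bigl(a(t-s+h,\theta)-a(t-s,\theta)\bigr)+N^{-1+o(1)}.
\]
The expected number of circuits is $N^{o(1)}$. Summing over $t$, the differences telescope, and we obtain $\sum_{t_0\le t\le4t_0}(1-a(t,1))\le N^{o(1)}$.

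Finally, let $t$ be Poisson with mean $\lambda$, where $\lambda$ is uniform in $[2t_0,3t_0]$. Then $t$ takes each value with probability at most $1/t_0$, and lies outside $[t_0,4t_0]$ with exponentially small probability. So $q=1-\exp(-\lambda N^{-k})$ works for some $\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{hit}]
Let $H$ have $k$ cells, with $b$ edges between cells. If $b=0$ there is nothing to prove. By counting tight subgraphs and by Theorem~\ref{jkv}, w.h.p.\ $p_-\le\tau_K\le p_+$, where $p_-=n^{-1/m}/\log n$ and $p_+=n^{-1/m+o(1)}$.

Reveal $S=S(G_{p_+})$ and the weights of its edges. We may assume that these show $\tau_K\in[p_-,p_+]$ and that $S$ has maximum degree $n^{o(1)}$. The other weights are independent, except that they are conditioned on $T\not\subseteq G_{p_+}$ for every tight $T\not\subseteq S$.

Choose $n/h$ disjoint copies of $K$ in $G_{\tau_K}$, and share the other vertices equally among the one-vertex cells. This partitions $[n]$ into $n/h$ embedded copies of each cell, which we call \emph{units}. Two units are \emph{close} if a path in $S$ of length at most $h$ joins them, so each is close to $n^{o(1)}$ others. By $k-1$ applications of Hall's theorem, we can group the units into $k$-tuples with one unit of each kind and no close pair. The Hajnal--Szemer\'edi theorem on equitable colourings \cite{HS} then divides the tuples into $n^{o(1)}$ classes, each of size $n^{1-o(1)}$ and without close pairs.

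Fix a class, with $N$ units of each kind. For a $k$-tuple $Q$ of its units, one of each kind, let $E(Q)$ be the set of $b$ pairs which complete $Q$ to a copy of $H$. It suffices to find, with probability $1-n^{-1+o(1)}$, a perfect matching of tuples $Q$ with $E(Q)\subseteq G_{p_-}$.

Go through all $N^k$ tuples in order, keeping a hypergraph $\cF$ of accepted ones. Skip $Q$ if $\cF+Q$ has a cycle of length at most $h$ or a degree above $\log^4N$. Otherwise $E(Q)$ is disjoint from $S$ and from $E(\cF)=\bigcup_{Q'\in\cF}E(Q')$. We claim that the event $A=\{E(Q)\subseteq G_{p_-}\}$ then satisfies
\begin{equation}\label{test}
\Pr(A\mid\text{history})\ge p_-^b/2.
\end{equation}
Take $q$ from Lemma~\ref{girth}; note that $q/p_-^b\to0$, as $b<m(k-1)$. Given \eqref{test}, we toss a coin with success probability at most $2q/p_-^b$, chosen so that $A$ and the coin both succeed with conditional probability exactly $q$. We reveal only whether both succeed, and accept $Q$ if so. Adding each skipped tuple independently with probability $q$ gives the random hypergraph of Lemma~\ref{girth}. Its degrees are at most $\log^4N$ with probability $1-N^{-\omega(1)}$, and then each of its edges that lies on no short cycle was accepted. This gives the matching.

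It remains to prove \eqref{test}. Fix the positive information about $S$ and $\cF$. What is left is a product measure conditioned on the failure of some increasing events $B$, one for each rejected tuple and one for each tight $T\not\subseteq S$. Harris's inequality, applied to the events not involving $E(Q)$, gives
\[
\Pr(A\mid\text{history})\ge p_-^b\Bigl(1-\sum_{B\text{ involving }E(Q)}\Pr(B\mid A)\Bigr),
\]
where the probabilities on the right are taken in the product measure. We show that the sum is $o(1)$.

For a rejected tuple $Q'$, view $E(Q')\cap E(\cF+Q)$ as a multigraph on the $k$ units of $Q'$, with $y\ge1$ edges and $z$ components. There are at most $n^{z-1+o(1)}$ tuples with given $y,z$, and each contributes at most $2qp_-^{-y}$. Their total is $n^{z-k+y/m+o(1)}=o(1)$, since $y<m(k-z)$ by Lemma~\ref{tight}(b).

For a tight $T$, let its edges in $S\cup E(\cF+Q)$ form a spanning subgraph with $y$ edges and $z$ components. The graphs with given $v(T),y,z$ contribute at most $n^{z-1+o(1)}p_+^{e(T)-y}=n^{z-v(T)+y/m+o(1)}$. This is $o(1)$ unless all $z$ components are tight.

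So suppose that a component $J$ meeting $E(Q)$ is tight. If its edges in $S$ divide $V(J)$ into $j$ connected pieces, then $J$ has at least $m(j-1)$ other edges. Each piece meets at most one unit of the class. Hence these other edges form a non-empty multigraph on at most $j\le h$ units. As $\cF+Q$ has no short cycle, each block of this multigraph lies within a single $E(Q')$. By Lemma~\ref{tight}(b) it has fewer than $m(j-1)$ edges, a contradiction.
\end{proof}

\section{Theorem \ref{local}}\label{sec:local}

Put $u^*=\limsup\E\val/n$. From good colourings along a subsequence we will extract a planted model which is defined for every $n$, and show that its network is close to the random one in relative entropy. We state the three steps, deduce the theorem, and then prove each step.

Each vertex has \emph{ports} $\pm1,\dots,\pm r$. If $g_iv=w$, an edge of type $i$ joins port $i$ of $v$ to port $-i$ of $w$. We now allow the $g_i$ to be partial injections, so that some ports are \emph{free}. The \emph{shape} of a vertex is its mark together with its set of free ports. If a random partial network $\cN$ has $M_i$ edges of type $i$, its \emph{deficit} is
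\[
\sum_i\E\log M_i!-\Ent(\cN\mid\text{shapes}),
\]
the relative entropy of its edges with respect to uniform matchings, given the shapes. Uniform matchings have linearly many cycles of bounded length with probability $e^{-\Omega(n\log n)}$. By \eqref{dv}, a network of deficit $O(n)$ therefore has $o(n)$ of them w.h.p.

A \emph{labelling} $\ell$ gives each port a label, with equal labels at the two ends of an edge. A \emph{scheme} is a law $P$, with finite support, for the mark and labels $(o,(\ell_i))$ of a vertex, whose label marginals satisfy $P_i=P_{-i}$. It is \emph{positive} if its support is the product of the supports of its coordinates. In the scheme $P^\theta$, the vertex is independently \emph{pinned} with probability $\theta$, meaning that its labels are appended to its mark.

In the random labelled tree $\tree(P,t)$ the root has law $P$, and each unused port is matched with probability $t$. The vertex across a matched port $i$ with label $x$ has law $P$ conditioned on $\ell_{-i}=x$. Labelled networks \emph{converge} to this tree if their empirical laws of labelled balls of each radius converge to it in probability.

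Fix a positive scheme $P$ and $t,\theta\in(0,1)$. A \emph{message} at port $j$ is a probability vector on the support of $P_j$. Given incoming messages $\mu_j$, with $\mu_j=P_j$ at free ports, an unpinned vertex with mark $o$ sends from port $i$ the belief propagation message
\[
\BP_i(x)\ \propto\sum_{\ell:\,\ell_i=x}P(o,\ell)\prod_{j\ne i}\frac{\mu_j(\ell_j)}{P_j(\ell_j)}.
\]
A pinned vertex sends the point mass at its label.

Let $\pi=(\pi_i)$, where $\pi_i$ is a law of a pair $(x,\mu)$ such that $x$ has law $P_i$, and has law $\mu$ given $\mu$. Send into each matched port $j$ of the root of $\tree(P^\theta,t)$ an independent message drawn from $\pi_{-j}$ given $x=\ell_j$. We call $\pi$ a \emph{fixed point} if $(\ell_i,\BP_i)$ then has law $\pi_i$ for every $i$. Its Bethe value is
\begin{equation}\label{bethe}
\cB(\pi)=\E\log\sum_{\ell}P^\theta(\ell\mid o)\prod_j\frac{\mu_j(\ell_j)}{P_j(\ell_j)}
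-t\sum_{i=1}^r\E\log\sum_x\frac{\mu(x)\mu'(x)}{P_i(x)},
\end{equation}
where $\mu,\mu'$ are drawn independently from $\pi_i,\pi_{-i}$ given a common label of law $P_i$.

Now make port $i$ of the root free. Draw messages in the same way on the edges $b$ between depths $T-1$ and $T$, and propagate them to the root. Let $d_b$ be the Euclidean diameter of the set of values taken by $\BP_i$ at the root as the message on $b$ alone varies. Let $\chi_T$ be $\E\sum_bd_b^2$, summed over $i$. The fixed point is \emph{stable} if $\sum_T\chi_T<\infty$.

\begin{lemma}\label{A}
For each $\varepsilon>0$ there are a positive scheme $P$ with the prescribed law of marks, $t\in(0,1)$ and $\theta_0\in(0,1/2)$ with the following properties.
\begin{enumerate}
\item[(a)] Colouring each vertex of $\tree(P,t)$ by a suitable function of its labels gives $\E\varphi_j\ge u^*-\varepsilon$ for all $j$, even if $\varphi_j$ is given its least value whenever the $R_0$-ball has a free port.
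\item[(b)] For each $\theta\le2\theta_0$ there are, along a subsequence of $n$, labelled networks converging to $\tree(P^\theta,t)$ with deficit at most $\varepsilon n$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{B}
If networks as in (b) exist, then $\cB(\pi)\le\varepsilon$ for every stable fixed point $\pi$.
\end{lemma}

\begin{lemma}\label{C}
Suppose that $\cB(\pi)\le\varepsilon$ for all $\theta\in[\theta_0,2\theta_0]$ and all stable fixed points. Then there are labelled networks, for all large $n$, which converge to $\tree(P,t)$ and have the following property. After the labels are forgotten and the free ports are matched uniformly, the relative entropy with respect to the random network is at most $\varepsilon n+o(n)$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{local}]
Changing a mark, or composing one $g_i$ with a transposition, changes $U$ by $O(1)$. Azuma's argument gives $\E e^{y(\val-\E\val)}\le e^{Cy^2n}$ for the random network and all real $y$, with $C$ independent of $\varepsilon$. The completed networks of Lemma~\ref{C} have $\E\val\ge(u^*-\varepsilon-o(1))n$. Applying \eqref{dv} with $\phi=\sqrt\varepsilon\,\val$, we find that the random network has $\liminf\E\val/n\ge u^*-O(\sqrt\varepsilon)$. So $\E\val/n\to u^*$, and concentration finishes the proof.
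\end{proof}

\subsection{Proof of Lemma \ref{A}}

We start from a good colouring and change a few edges so as to make its local statistics Markov. The argument is a local version of Marton's coupling \cite{Ma}.

Take a subsequence along which $\E\val/n\to u^*$. Given the random network $\cN$, choose $\sigma$ with probability $e^{\beta U(\sigma,\cN)}/Z_\beta(\cN)$. For a large constant $\beta$, w.h.p.\ $U\ge(u^*-\varepsilon/2)n$. Along a further subsequence the empirical pattern law of $(o,\sigma)$ converges in distribution. Choose an invariant process $X$ whose law is in the support of the limit, and condition on the empirical law lying in a slowly shrinking neighbourhood of it. Then $\E\varphi_j(X)\ge u^*-\varepsilon/2$. The conditioning has probability $e^{-o(n)}$, so the chain rule gives
\begin{equation}\label{gibbs}
\Ent(\cN\mid o)=r\log n!-o(n),\qquad \Ent(\sigma\mid\cN)=\E(\log Z_\beta-\beta U)-o(n).
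\end{equation}
In particular $f\ge0$ in Theorem~\ref{bowen}. Given $\delta>0$, choose $R\ge R_0$ with $f_R\le f+\delta$.

Label each edge by the ordered pair of $R$-patterns at its ends, and let $P^*$ be the scheme that $X$ induces. Bounding the entropy of the labels at a vertex one port at a time, given its own pattern, shows that
\begin{equation}\label{star}
\Ent(P^*)-\sum_{i=1}^r\Ent(P^*_i)\le f_R.
\end{equation}

Give each edge, and its two ports, an independent uniform \emph{round} in $[J]$. In the tree coloured by $X$, consider an edge of type $i$ and round $j$. Let $V,V'$ be the components of its ends in the forest of edges of earlier rounds, with the labels and rounds of all their ports. Put $I_{ij}=\Inf(V;V'\mid\text{label of the edge})$. We claim that
\begin{equation}\label{info}
\frac1J\sum_{i,j}I_{ij}\le\delta.
\end{equation}
By Theorem~\ref{bowen} there are, along some sequence of $n$, random coloured networks whose pattern laws tend to $X$ and whose entropy is at least $r\log n!+fn-o(n)$. Their labellings have entropy at most $n\Ent(P^*)+o(n)$. Given the labelling, the logarithm of the number of compatible networks is $r\log n!-n\sum_i\Ent(P_i^*)+o(n)$.

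We can improve the last count by revealing the rounds of the ports and then the edges round by round. If the ports on both sides of a matching of size $M$ are divided into boundedly many classes, its \emph{table} records the number of edges between each pair of classes. The number of matchings with a table of mutual information $I$ is
\begin{equation}\label{table}
M!\,e^{-MI+O(\log M)}.
\end{equation}
In round $j$, classify ports by their balls of a fixed radius in the earlier rounds. The saving in entropy for type $i$ is then $n/J$ times a quantity which tends to $I_{ij}$ as the radius grows. Together with \eqref{star}, this proves \eqref{info}.

We now turn $\cN$ into a network $\cN'$ round by round, keeping the label and round of every port. In round $j$, classify its ports by their balls of radius $J$ in the earlier rounds of $\cN'$, including labels and rounds. For each type and label, round the product table to an integer table with the same margins. Replace the matching in $\cN$ by one with this table, chosen uniformly among those which retain the most edges. We need three properties of $\cN'$.

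\emph{Few edges change.} Between each pair of classes a uniform subset of the old edges is kept, and the new edges join uniformly chosen released ports of the required classes. So, by induction on $j$, the union of $\cN$ with the rounds of $\cN'$ before $j$ has a local limit in probability. In it, the fate of an old edge depends only on the classes of its ends and an independent coin, while each new edge leads to an independently sampled piece. Consequently the classes at the two ends of an old edge of round $j$ are generated independently from $V$ and from $V'$. Their mutual information given the label is thus at most $I_{ij}$. The proportion of edges replaced is the total variation distance between the two tables. By Pinsker's inequality and \eqref{info}, at most $n\sqrt{r\delta}+o(n)$ edges change in expectation.

\emph{Entropy does not fall.} Condition on the labels, the rounds of the ports, and the earlier rounds of both networks. Revealing the old tables costs $O(\log n)$. Our rule commutes with class-preserving permutations of ports, so it takes the uniform law on matchings with the old table to the uniform law on those with the new one. By \eqref{table} the second set is at least as large, up to a polynomial factor. Since a random map cannot increase relative entropy, the new round has at least the entropy of the old one, less $O(\log n)$.

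Sum over the rounds, noting that the earlier rounds of $\cN'$ give no further information about $\cN$. The assignment of rounds has entropy exactly $rn\log J$ given $(\cN,\ell)$, and at most this given $(\cN',\ell)$. Hence
\begin{equation}\label{nofall}
\Ent(\cN'\mid\ell)\ge\Ent(\cN\mid\ell)-o(n).
\end{equation}

\emph{The statistics are Markov.} Consider a subtree with at most $J$ edges, all in different rounds. By construction, the two sides of its latest edge are asymptotically independent in $\cN'$, given the label and round of that edge. By induction its frequency is that in $\tree(P^*,1)$ with independent uniform rounds. Letting $J\to\infty$ slowly, $\cN'$ converges to $\tree(P^*,1)$.

Rewiring that preserves labels preserves all patterns of radius at most $R$, by induction on the radius. So $U(\sigma,\cN')=U(\sigma,\cN)$, and $\sigma$ and $\ell$ determine each other given either network. By \eqref{dv} and \eqref{gibbs},
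\[
\Ent(\sigma\mid\cN')\le\E(\log Z_\beta(\cN')-\beta U)\le\Ent(\sigma\mid\cN)+O(\beta\sqrt\delta\,n).
\]
By \eqref{nofall}, $\Ent(\cN',\sigma\mid o)\ge\Ent(\cN,\sigma\mid o)-o(n)$. Therefore $\cN'$ has deficit $O(\beta\sqrt\delta\,n)$. The implied constant does not depend on $R$, so we may choose $\delta$ to make this at most $\varepsilon n/2$.

Finally take $\theta_0$ small in terms of $R$ and $\varepsilon$. Select each vertex with probability $\theta_0$ and, independently for each $i$, permute the $i$th ports of the selected vertices uniformly, with their labels and edges. This replaces $P^*$ by its mixture $P$ with the product of its marginals, which is positive. Then keep each edge with probability $t=1-\theta_0$. Both operations preserve uniform matchings, so neither increases the deficit. Pinning increases it by at most $\theta n\Ent(P)\le\varepsilon n/2$. An $R_0$-ball is affected by the two operations with probability $O(\theta_0)$, so (a) and (b) both hold. \qed

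\subsection{Proof of Lemma \ref{B}}

We place messages of law $\pi$ on the network and count the networks which can carry them.

\emph{An entropy inequality.} An \emph{arc} is an edge with a direction. Let $Y$ give each arc a value in a finite set, determined by the shapes, labels and independent noise within a bounded distance. On the tree, let $Y_*$ be the values on the arcs into and out of the root, and $Y_i$ those on an edge of type $i$. Put
\[
\Sigma(Y)=\Ent(Y_*\mid\text{shape of the root})-t\sum_{i=1}^r\Ent(Y_i).
\]
Given the shapes, $Y$ has entropy at most $n\Ent(Y_*\mid\text{shape})+o(n)$. Given also the values at all ports, the edges have entropy at most $\sum_i(\E\log M_i!-tn\Ent(Y_i))+o(n)$. Comparing with the deficit, we get a form of the star--edge inequality of \cite{Bo2,BS}:
\begin{equation}\label{se}
\limsup\Ent(Y\mid\cN,\ell)/n\le\Sigma(Y)+\varepsilon.
\end{equation}
This extends by truncation to lattice-valued $Y$ with uniformly bounded second moments, since truncation changes each entropy by an arbitrarily small amount per arc.

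\emph{The messages are local.} Since $\pi$ is a fixed point, there is a consistent family of messages on the half-tree behind an arc $a$. Given the shapes and labels down to depth $T$, the messages at that depth are independent. By the Efron--Stein inequality, the expected conditional variance of $\mu_a$ is at most $\chi_T$, which tends to zero. So $\mu_a$ is a function of the shapes and labels behind $a$; in the language of \cite{AB}, it is endogenous. This defines messages on all arcs, satisfying $\mu=\BP(\mu)$.

By positivity we can extend the maps $\BP_i$ to the affine spaces of vectors with sum one, with bounded first and second derivatives. Let $B$ be the derivative of $\BP$ at $\mu$, a block matrix indexed by arcs. The block $(B^j)_{ab}$ is the derivative of $\mu_a$ with respect to a message $\mu_b$ which is $j$ steps behind it. It vanishes if a vertex between them is pinned. Otherwise
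\begin{equation}\label{mix}
\mu_a=\frac{\sum_x\mu_b(x)w(x)\,\mu_a^x}{\sum_x\mu_b(x)w(x)},
\end{equation}
where $\mu_a^x$ is the output for a point mass at $x$, and the weights $w(x)$ have bounded ratios by positivity. So the block has norm $O(d_b)$, and the mean squared norm of a row of $B^j$ is $O(\chi_j)$.

\emph{Perturbing the messages.} Rounding $\mu$ would spoil the equations $\mu=\BP(\mu)$, so we first add noise which follows their linearisation. By stability there are arbitrarily large $L$ with $\chi_L\le1/L$. Fix one, and put
\[
s=L^{-1/4},\qquad A=\sum_{j<L}B^j,\qquad W=\mu+\eta(A\xi+s\xi'),
\]
where $\xi,\xi'$ are independent standard Gaussian vectors on the arcs. Let $d$ be the expected total dimension of the messages leaving a vertex, and put $\kappa=\frac d2\log(2\pi e\eta^2)$. Define $\Sigma(W)$ using differential entropies. We claim that
\begin{equation}\label{upper}
\Sigma(W)\le\kappa-\cB(\pi)+O(L^{-1/2})+o_{\eta\to0}(1).
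\end{equation}

As $\eta\to0$, the residual $(W-\BP(W))/\eta$ tends in $L^2$ to $\xi-B^L\xi+s(I-B)\xi'$. Gaussians maximise entropy for a given second moment. So, given the incoming values at the root, the outgoing ones have entropy at most $\kappa+O(L^{-1/2})$.

In the remaining terms of $\Sigma(W)$ the entropies of single arcs cancel. They leave $t\sum_iI_i-D_*$, where $I_i$ is the mutual information between the two arcs of an edge of type $i$, and $D_*$ is the mean relative entropy of the incoming values, given the shape, with respect to the product of their unconditional laws. With $\mu$ in place of $W$, Bayes' rule shows that $D_*$ and the $I_i$ are exactly the expectations in \eqref{bethe}.

By lower semicontinuity, the limit inferior of $D_*$ as $\eta\to0$ is at least its value for $\mu$. Also $W_a$ depends only on the noise, shapes and messages behind $a$, given which the label of $a$ has law $\mu_a$. The two sides of an edge are independent given its label, so by data processing $I_i$ is at most its value for $\mu$. This proves \eqref{upper}.

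Now round $W$ to a fine lattice, replace $\mu$ (also inside $B$) by its conditional expectation given a large finite radius, and apply \eqref{se}. Let the radius tend to infinity and then the mesh to zero. The entropies in $\Sigma$ converge, because $W$ is a mixture of Gaussians with bounded means and with covariances bounded above and below. The terms involving the mesh are the same on both sides of \eqref{se}. Given $(\cN,\ell)$, the vector $W$ is Gaussian with covariance $\eta^2(AA^{\mathsf T}+s^2I)$. The lemma therefore follows from \eqref{upper}, on letting $\eta\to0$ and then $L\to\infty$, once we show that on the finite networks
\begin{equation}\label{det}
\frac1{2n}\log\det(AA^{\mathsf T}+s^2I)\ge-O(L^{-1/4}\log L)-o(1).
\end{equation}
Here and below, $o(1)$ refers to convergence in probability as $n$ and then the radius tend to infinity. For fixed $L$ the left side is bounded.

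\emph{The determinant.} For $z\in[0,1]$ write $A=\sum_{j<L}z^jB^j$, $M=I-zB$ and $E=z^LB^L$, so that $AM=MA=I-E$. Put
\[
A^+=A^{\mathsf T}(AA^{\mathsf T}+s^2I)^{-1},\qquad \Lambda=I-A^+A=s^2(A^{\mathsf T}A+s^2I)^{-1}.
\]
In operator norm $\|A^+\|\le1/s$, $\|A\Lambda\|\le s$ and $\|M\|=O(1)$. Write $\|Q\|_2^2=\tr(Q^{\mathsf T}Q)/n$. The identities $\Lambda=MA\Lambda+E\Lambda$ and $A^+=(I-\Lambda)M+A^+E$ give
\[
\|A^+-M\|_2=O(s+\|E\|_2/s)=O(L^{-1/4})+o(1).
\]
The derivative in $z$ of the left side of \eqref{det} is $\tr(A^+A')/n$, where $A'=dA/dz$. As the networks are locally trees, $\tr B^j=o(n)$ for $j\ge1$, and so $\tr(MA')=o(n)$. For the same reason different powers of $B$ have asymptotically disjoint supports, whence
\[
\|A'\|_2^2=O\Bigl(\sum_{j<L}j^2z^{2j-2}\chi_j\Bigr)+o(1)=O\bigl(\min\{L,(1-z)^{-1}\}^2\bigr).
\]
The logarithm is non-negative at $z=0$. Applying the Cauchy--Schwarz inequality and integrating over $z$ gives \eqref{det}. \qed

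\subsection{Proof of Lemma \ref{C}}

We use the scheme of Aizenman, Sims and Starr \cite{ASS} together with pinning \cite{Mo}, in the manner of \cite{CKPZ}.

\emph{The planted model.} Let $\lambda=tn+O(1)$. Take $n$ independent vertices of law $P^\theta$, and let $N_{i,x}$ of them have label $x$ at port $i$. For $i>0$ take independent Poisson variables $M_{i,x}$ of mean $\lambda P_i(x)$. Place a uniform matching of size $M_{i,x}$ between the ports $i$ and $-i$ with label $x$. We condition on there being enough ports; this fails with exponentially small probability, which is negligible in all that follows. Without its pins, this network converges to $\tree(P,t)$.

In the null model the marks have the same law, and each type of edge forms a uniform partial injection of Poisson size with mean $\lambda$. With labels hidden, the likelihood ratio of the planted to the null model is
\[
Z(\cN)=\sum_\ell\prod_vP^\theta(\ell_v\mid o_v)\prod_{i=1}^r(n)_{M_i}^2\prod_x\frac{P_i(x)^{M_{i,x}}}{(N_{i,x})_{M_{i,x}}(N_{-i,x})_{M_{i,x}}},
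\]
where $(n)_M$ is a falling factorial. The summands are proportional to the posterior probabilities of the labellings. Put $\Phi_\theta(n,\lambda)=\E\log Z$. Forgetting pins and completing the permutations turns the null model into the random network, and cannot increase relative entropy. So it is enough to show that the average of $\Phi_\theta(n,tn)$ over $\theta\in[\theta_0,2\theta_0]$ is at most $\varepsilon n+o(n)$. We use three observations.

(i) The true labelling is a sample from the posterior. So, with probability $1-n^{-\omega(1)}$, all but a proportion $n^{-\omega(1)}$ of $Z$ comes from labellings whose counts $N_{i,x},M_{i,x}$ are within $n^{2/3}$ of their means. For these, up to a factor $1+o(1)$, adding a vertex with free ports multiplies the summand by $P^\theta(\ell_v\mid o_v)$, and adding an edge of type $i$ and label $x$ multiplies it by $1/P_i(x)$. By positivity, resetting a free port to its true label costs a bounded factor. Thus a bounded number of additions consistent with the true labels changes $\log Z$ by $O(1)$. On the exceptional event we use $|\log Z|=O(n\log n)$.

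(ii) Delete the ball of a fixed radius around a given vertex, leaving $\cN^-$. Up to $o(1)$ in total variation, the ball is distributed as in $\tree(P^\theta,t)$ and $\cN^-$ is an independent planted network. This is because the exploration probabilities converge uniformly over the counts in (i), while a bounded shift changes the law of each $M_{i,x}$ by $o(1)$. By symmetry, the edges leaving the ball go to uniformly random free ports of $\cN^-$ with the required types and labels.

(iii) Adding boundedly many random vertices to the pinned set changes its law by $o(1)$ in total variation. It therefore changes the conditional entropy of the labels of another vertex by $o(1)$. Hence the labels of any bounded number of random vertices, or of random free ports, are asymptotically independent under the posterior.

\emph{Increments.} Let $\hat\pi_i$ be the empirical law, over the free ports $i$ of $\cN$, of the pair formed by the true label and its posterior marginal. By (i) and (iii), adding a planted edge of type $i$ changes $\log Z$, in expectation and up to $o(1)$, by the $i$th edge expectation in \eqref{bethe} evaluated at $\hat\pi$. Call the mean of this $\epsilon_i$, and let $\zeta$ be the mean of the first term of \eqref{bethe} at $\hat\pi$. Then
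\[
\Phi_\theta(n,\lambda+t)-\Phi_\theta(n,\lambda)=t\sum_i\epsilon_i+o(1).
\]

Next delete the last vertex of a planted network on $n+1$ vertices. Reinserting its edges, with the same types and labels, at uniformly random suitable free ports gives a planted network on $n$ vertices with the same $\lambda$. Compare both networks with the common part $\cN^-$, using (i)--(iii). This gives
\[
\Phi_\theta(n+1,\lambda)-\Phi_\theta(n,\lambda)=\zeta-2t\sum_i\epsilon_i+o(1).
\]
A bounded change in $\lambda$ alters the law of $\hat\pi$ by $o(1)$, so
\begin{equation}\label{incr}
\Delta_n(\theta):=\Phi_\theta(n+1,t(n+1))-\Phi_\theta(n,tn)=\E\,\cB(\hat\pi)+o(1).
\end{equation}
By (i), $\Delta_n(\theta)$ is bounded uniformly in $n$ and $\theta$. Also the marginal of a free port gives its true label probability $\Omega(1)$, and $\cB$ is bounded and continuous on laws with this property.

\emph{Limits are fixed points.} Fix $\theta$, and suppose that $\hat\pi$ converges in distribution to a random $\pi$ along a subsequence. The true labels are a posterior sample, so (iii) and a second moment estimate show that under $\pi_i$ the label has law $\mu$ given $\mu$.

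Now remove a ball as in (ii). By (i) and (iii), the posterior on the ball is asymptotically the posterior on a tree whose boundary messages are drawn independently from $\hat\pi(\cN^-)$ given their labels. For the same reason, the marginal of a further random free port changes by $o(1)$, so $\hat\pi(\cN^-)$ and $\hat\pi(\cN)$ have the same limit. Apply this to the single vertex carrying a random free port $i$. Given $\pi$, the label and marginal of this port have law $\pi_i$, and they also have the law of $(\ell_i,\BP_i)$. So $\pi$ is almost surely a fixed point.

\emph{Most limits are stable.} Let $\ell_v$ denote all the labels at $v$, and put $\Xi_n(\theta)=\sum_{v\ne1}\Inf(\ell_1;\ell_v\mid\cN)$. Let $\psi(\theta)$ be the entropy of $\ell_1$ given the network with the pin at vertex $1$, if any, withheld. Then $-\psi'(\theta)$ is the same sum with the pins at $1$ and $v$ withheld, and this is at least $\Xi_n(\theta)$. Hence
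\begin{equation}\label{susc}
\int_{\theta_0}^{2\theta_0}\Xi_n(\theta)\,d\theta\le\Ent(P).
\end{equation}

Suppose that $\Xi_n(\theta)$ is bounded along our subsequence. Restrict the sum to a ball around vertex $1$, pass to the limit, and let the radius grow. We find that, for almost every $\pi$, the posterior mutual informations between the root and the other vertices of the tree have finite expected sum. This remains true when port $i$ of the root is conditioned to be free.

Let $b$ be an arc towards the root, leaving a vertex $v$. If $v$ is unpinned and $d_b>0$, every label on $b$ has posterior probability $\Omega(1)$. Then \eqref{mix} and Pinsker's inequality bound $d_b^2$ by a constant times the mutual information between $v$ and the root. Since $d_b$ is independent of whether $v$ is pinned, $\sum_T\chi_T<\infty$. So $\pi$ is almost surely stable, and \eqref{incr} gives $\limsup\Delta_n(\theta)\le\varepsilon$ along the subsequence.

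It follows that $\max\{\Delta_n(\theta)-\varepsilon,0\}\,\mathbf 1\{\Xi_n(\theta)\le C\}\to0$ for every $\theta$ and $C$. By \eqref{susc} and bounded convergence, the average of $\Delta_n(\theta)$ over $\theta$ is at most $\varepsilon+O(1/C)+o(1)$. Sum over $n$ and let $C\to\infty$. \qed

\section{Conclusion}

For every non-vertex-balanced $H$, the factor appears exactly when the core has been packed $n/h$ times. This happens at $p=(c_H+o(1))n^{-1/m(H)}$, within a window of relative width $\Theta(n^{-1/2})$. In particular $c_H$ depends only on the core of $H$ and on its number of vertices.

We have characterised $c_H$ by the equation $\gamma(c_H)=1/h$, but have not given a closed formula for it. Our proof gives no rate of convergence, so we cannot replace $p_0$ by $c_Hn^{-1/m}$ in Theorem~\ref{window}. Nor have we determined a limiting distribution within the window.

\begin{thebibliography}{99}
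\bibitem{ASS} M. Aizenman, R. Sims and S. Starr, Extended variational principle for the Sherrington--Kirkpatrick spin-glass model, \emph{Phys. Rev. B} 68 (2003).
\bibitem{AB} D. Aldous and A. Bandyopadhyay, A survey of max-type recursive distributional equations, \emph{Ann. Appl. Probab.} 15 (2005).
\bibitem{AY} N. Alon and R. Yuster, Threshold functions for $H$-factors, \emph{Combin. Probab. Comput.} 2 (1993).
\bibitem{BBS} \'A. Backhausz, C. Bordenave and B. Szegedy, Typicality and entropy of processes on infinite trees, arXiv:2102.02653.
\bibitem{BS} \'A. Backhausz and B. Szegedy, On large-girth regular graphs and random processes on trees, \emph{Random Structures Algorithms} 53 (2018).
\bibitem{BGT} M. Bayati, D. Gamarnik and P. Tetali, Combinatorial approach to the interpolation method and scaling limits in sparse random graphs, \emph{Ann. Probab.} 41 (2013).
\bibitem{Bo1} L. Bowen, A measure-conjugacy invariant for free group actions, \emph{Ann. of Math.} 171 (2010).
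\bibitem{Bo2} L. Bowen, The ergodic theory of free group actions: entropy and the $f$-invariant, \emph{Groups Geom. Dyn.} 4 (2010).
\bibitem{BHKMP} F. Burghart, A. Heckel, M. Kaufmann, N. M\"uller and M. Pasch, Sharp thresholds for factors in random graphs, arXiv:2411.14138.
\bibitem{CKPZ} A. Coja-Oghlan, F. Krzakala, W. Perkins and L. Zdeborov\'a, Information-theoretic thresholds from the cavity method, \emph{Adv. Math.} 333 (2018).
\bibitem{FKNP} K. Frankston, J. Kahn, B. Narayanan and J. Park, Thresholds versus fractional expectation-thresholds, \emph{Ann. of Math.} 194 (2021).
\bibitem{GM} S. Gerke and A. McDowell, Nonvertex-balanced factors in random graphs, \emph{J. Graph Theory} 78 (2015); arXiv:1304.3000.
\bibitem{HS} A. Hajnal and E. Szemer\'edi, Proof of a conjecture of P. Erd\H{o}s, in \emph{Combinatorial Theory and its Applications II}, North-Holland, 1970.
\bibitem{HLS} H. Hatami, L. Lov\'asz and B. Szegedy, Limits of locally-globally convergent graph sequences, \emph{Geom. Funct. Anal.} 24 (2014).
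\bibitem{He} A. Heckel, Random triangles in random graphs, \emph{Random Structures Algorithms} 59 (2021).
\bibitem{HKMP} A. Heckel, M. Kaufmann, N. M\"uller and M. Pasch, The hitting time of clique factors, \emph{Random Structures Algorithms} 65 (2024).
\bibitem{Ho} F.-H. Ho, Convergence of the free energy of vector spin glasses with non-convex interactions, arXiv:2609.39307.
\bibitem{JLR} S. Janson, T. {\L}uczak and A. Ruci\'nski, \emph{Random Graphs}, Wiley, 2000.
\bibitem{JKV} A. Johansson, J. Kahn and V. Vu, Factors in random graphs, \emph{Random Structures Algorithms} 33 (2008).
\bibitem{Kahn} J. Kahn, Asymptotics for Shamir's problem, \emph{Adv. Math.} 422 (2023).
\bibitem{KS} R. Karp and M. Sipser, Maximum matchings in sparse random graphs, \emph{Proc. 22nd FOCS} (1981).
\bibitem{Ma} K. Marton, A simple proof of the blowing-up lemma, \emph{IEEE Trans. Inform. Theory} 32 (1986).
\bibitem{Mo} A. Montanari, Estimating random variables from random sparse observations, \emph{Eur. Trans. Telecommun.} 19 (2008).
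\bibitem{Ri} O. Riordan, Random cliques in random graphs and sharp thresholds for $F$-factors, \emph{Random Structures Algorithms} 61 (2022).
\bibitem{Ru} A. Ruci\'nski, Matching and covering the vertices of a random graph by copies of a given graph, \emph{Discrete Math.} 105 (1992).
\end{thebibliography}
\end{document}
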